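\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{quest}{Question}

\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{notation}[theo]{Notation}

\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\lVert #1\rVert}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title{On the growth tightness of groups\\ with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

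\begin{document}

\maketitle

\begin{abstract}
We prove that a finitely generated group with positive first $\ell^2$-Betti number is growth tight for every finite generating set. The same holds for every geometric action of a non-amenable group $G$ which has an unbounded quasi-cocycle with values in $\ell^p(G)$ for some finite $p$.
\end{abstract}

\section{Introduction}

Does a group grow strictly faster than its quotients? A group $G$ with a finite generating set is called \emph{growth tight} if, for every infinite normal subgroup $N$, the exponential growth rate of $G/N$ is strictly smaller than that of $G$. Free groups of rank at least two have this property, whereas $F_2\times F_2$ with its usual generators does not. The problem of deciding which groups are growth tight goes back to Grigorchuk and de la Harpe~\cite{GH}. A positive first $\ell^2$-Betti number is known to give a lower bound on the growth rate that is valid for all generating sets~\cite{LPV}, and it excludes products of two infinite groups. This leads to the following case of the problem.

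\begin{quest}
Is a finitely generated group with positive first $\ell^2$-Betti number growth tight for every finite generating set?
\end{quest}

Growth tightness was proved for hyperbolic groups by Arzhantseva and Lysenok~\cite{AL}, for free products by Sambusetti~\cite{Sam1}, and for groups with a strongly contracting element by Yang~\cite{Yang} and by Arzhantseva, Cashen and Tao~\cite{ACT} (elementary groups being excluded each time). The strongest result we know of for arbitrary generating sets is the recent theorem of Ding and Yang~\cite{DY}, which covers all finitely generated acylindrically hyperbolic groups. In each of these cases the group has an element of infinite order which behaves like a hyperbolic isometry. A group with positive first $\ell^2$-Betti number, on the other hand, can be a torsion group~\cite{Osin1,LO}.

We answer the question positively, under a hypothesis which also holds for all acylindrically hyperbolic groups, and for more general metrics than word metrics (see Theorem~\ref{theo:main} and Corollary~\ref{cor:groups}).

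\begin{theo*}
Let $G$ be a non-amenable group with an unbounded quasi-cocycle $G\to\ell^p(G)$, for some $1\le p<\infty$. Then every proper cobounded isometric action of $G$ on a geodesic metric space is growth tight. In particular, a finitely generated group with positive first $\ell^2$-Betti number is growth tight for every finite generating set.
\end{theo*}

To prove this, we take a geodesic word for a random element of $G/N$, and we insert a fixed element $h\in N$ after each letter with a small probability $\eps$. The image in $G/N$ is unchanged, and the expected length increases by $O(\eps)$ per letter. We then show two things. First, near a typical point of the word, the value of the quasi-cocycle is determined up to a bounded error by the nearby letters. Second, $h$ can be chosen so that inserting it often changes this value by more than that error. The insertions can thus be partly recovered from the resulting element of $G$, and they add more entropy than their length can account for.

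Several ingredients are classical. Inserting elements of $N$ between representatives of elements of $G/N$ is the usual approach to growth tightness~\cite{Sam1,ACT}, and weighing the number of positions for a modification against its cost is the principle of Kesten's pattern theorem~\cite{Kesten}. The way normality is used in Proposition~\ref{prop:detect} is adapted from a standard argument for cocycles and quasi-cocycles in the regular representation~\cite{PT,Thom}. The main new point is the locality statement, Proposition~\ref{prop:local}. It replaces negative curvature by the fact that $G/N$ has exponentially many geodesics.

The question also has a Riemannian version, in which one compares the volume entropy of the universal cover of a closed manifold with that of its other normal covers. This version was treated by Sambusetti~\cite{Sam2} in negative curvature and by Sabourau~\cite{Sab} for hyperbolic fundamental groups; see also \cite{Yang,ACT}. Corollary~\ref{cor:riem} gives the strict inequality for every metric when the fundamental group is acylindrically hyperbolic or has positive first $\ell^2$-Betti number.

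\section{Definitions}

\subsection{Growth rates}

We call an isometric action of a group $G$ on a geodesic metric space $X$ \emph{geometric} if it is proper and cobounded. Thus, having fixed a base point $o\in X$ and put $|g|=d(o,go)$, we require that the sets $\{g\in G : |g|\le r\}$ be finite, and that there be $\rho\ge0$ such that every point of $X$ is within distance $\rho$ of a point of $Go$. The main example is the action of $G$ on its Cayley graph for a finite generating set.

Let $N$ be a normal subgroup of $G$, and let $\pi\colon G\to G/N$ be the projection. For $q\in G/N$ we put $|q|=\min\{|g| : \pi(g)=q\}$. Both functions $|\cdot|$ are subadditive.

\begin{defi}[growth rate, growth tightness]
The \emph{growth rate} of $G/N$ is
\[\omega(G/N)=\limsup_{r\to\infty}\frac1r\log\#\{q\in G/N : |q|\le r\},\]
and $\omega(G)$ is the case $N=\{1\}$. The action is \emph{growth tight} if $\omega(G/N)<\omega(G)$ for every infinite normal subgroup $N$.
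\end{defi}

We denote by $S$ the finite set $\{g\in G : |g|\le 2\rho+1\}$, which contains $1$. By subdividing a geodesic, we see that an element $g$ with $|g|\le n$, where $n\ge1$, is a product of $n$ elements of~$S$. Hence $S$ generates $G$, and $\omega(G)$ is finite. If $G$ is non-amenable, it has exponential word growth, and so $\omega(G)>0$.

\subsection{Quasi-cocycles}

We fix $1\le p<\infty$. The group $G$ acts on the functions $f\colon G\to\R$ by $(gf)(y)=f(g^{-1}y)$. We write $\norm f\in[0,\infty]$ for the $\ell^p$-norm of $f$, and $\norm f_F$ for the norm of its restriction to a subset $F\subset G$.

\begin{defi}[quasi-cocycle]
A map $b\colon G\to\ell^p(G)$ is a \emph{quasi-cocycle} if there is a constant $D\ge1$ such that
\begin{equation}\label{eq:qc}
\norm{b(gg')-b(g)-g\,b(g')}\le D\qquad\text{for all }g,g'\in G.
\end{equation}
It is a \emph{cocycle} if the left-hand side always vanishes, and it is \emph{unbounded} if $\sup_g\norm{b(g)}=\infty$.
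\end{defi}

After changing one value of $b$ and increasing $D$, we can and will assume that $b(1)=0$. For $x,x'\in G$ we put $B(x,x')=x\,b(x^{-1}x')$. Then $B(x,x)=0$, and \eqref{eq:qc} becomes
\begin{equation}\label{eq:B}
\norm{B(x,x'')-B(x,x')-B(x',x'')}\le D .
\end{equation}

We shall use non-amenability through the failure of Reiter's condition: if $G$ is non-amenable, there is a constant $C_0$ such that
\begin{equation}\label{eq:reiter}
\norm f\le C_0\sum_{s\in S}\norm{sf-f}\qquad\text{for all finitely supported }f\colon G\to\R .
\end{equation}

\subsection{Entropy}

For random variables with finitely many values, $H$ denotes the Shannon entropy and $I$ the mutual information, with natural logarithms. Their basic properties, in particular the chain rule, can be found in~\cite{CT}. The following lemma measures what is learned about a rare event from a test which seldom gives a positive answer.

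\begin{lem}\label{lem:test}
Let $\eta$ and $Z$ be random variables with values in $\{0,1\}$. Suppose that $\PP(\eta=1)=\eps>0$, that $\PP(Z=1\mid\eta=1)\ge c>0$ and that $\PP(Z=1)\le v<1$. Then
\[I(\eta;Z)\ge\eps\bigl(c\log(1/v)-\log2\bigr).\]
\end{lem}

\begin{proof}
The mutual information is the average, over the two values of $\eta$, of the relative entropy of the conditional law of $Z$ with respect to the law of $Z$. The term for $\eta=0$ is nonnegative. The term for $\eta=1$ has weight $\eps$, and equals
\[\sum_{z\in\{0,1\}}\PP(Z=z\mid\eta=1)\log\frac1{\PP(Z=z)}-H(Z\mid\eta=1)\ \ge\ c\log(1/v)-\log2.\qedhere\]
\end{proof}

\section{Properties of random geodesic words}\label{sec:words}

In this section we fix a geometric action of $G$, a quasi-cocycle $b\colon G\to\ell^p(G)$, and a normal subgroup $N$ such that the quotient $Q=G/N$ has positive growth rate $\omega=\omega(Q)$.

For $n\ge1$, let $Q_n=\{q\in Q : n-1<|q|\le n\}$. Since $\omega>0$, there is an infinite sequence of integers $n$ along which
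\begin{equation}\label{eq:Qn}
\#Q_n=e^{\omega n+o(n)}.
\end{equation}
From now on $n$ belongs to this sequence, and all limits in $n$ are taken along it.

\begin{lem}\label{lem:coding}
For each $q\in Q_n$ there are $a_1,\dots,a_n\in S$ with $\pi(a_1\cdots a_n)=q$ such that:
\begin{enumerate}[\rm (i)]
\item $|a_{s+1}\cdots a_t|\le t-s+2\rho$ for all $0\le s\le t\le n$;
\item the map $t\mapsto\pi(a_1\cdots a_t)$ takes each value at most $M=2\rho+2$ times.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $g\in\pi^{-1}(q)$ with $|g|=|q|$, and a geodesic from $o$ to $go$. For $0\le t<n$ let $o_t$ be its point at distance $t$ from $o$, and let $o_n=go$. Choose $g_t\in G$ with $d(g_to,o_t)\le\rho$, taking $g_0=1$ and $g_n=g$. The elements $a_t=g_{t-1}^{-1}g_t$ satisfy (i), and so lie in $S$. Moreover $|\pi(g_t)|\le t+\rho$, and $|\pi(g_t)|\ge|q|-|g_t^{-1}g|>t-1-\rho$. The value of $\pi(g_t)$ therefore confines $t$ to an interval of length $2\rho+1$, which gives (ii).
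\end{proof}

We fix such a word for each $q$, and call it the \emph{geodesic word} of $q$.

\begin{defi}[random word with insertions]\label{def:model}
Let $h\in N$ and $\eps\in[0,1]$. We consider the following independent random variables:
\begin{itemize}
\item a uniform element $q$ of $Q_n$, with geodesic word $a_1\cdots a_n$;
\item variables $\eta_1,\dots,\eta_n\in\{0,1\}$, each equal to $1$ with probability $\eps$;
\item a uniform position $\tau\in\{1,\dots,n\}$.
\end{itemize}
We put $x_t=a_1h^{\eta_1}\cdots a_th^{\eta_t}$ for $0\le t\le n$, and $x_t=x_n$ for $t>n$.
\end{defi}

Note that $\pi(x_t)=\pi(a_1\cdots a_t)$ for $t\le n$, whatever the insertions.

Our first objective is to show that long subwords representing elements of a small set occur at few positions. Let $R\ge1$ be an integer, and let $(\mathcal B_l)_{l\ge R}$ be subsets of $Q$. We say that a position $t\in\{1,\dots,n\}$ is \emph{bad} for this family if there is $l\ge R$ such that $t+l\le n$ and $\pi(a_{t+1}\cdots a_{t+l})\in\mathcal B_l$.

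\begin{lem}\label{lem:rare}
For every $\delta>0$ there is $R_0$ with the following property. If $R\ge R_0$, and if $\#\mathcal B_l\le e^{\omega l/2}$ for all $l\ge R$, then
\[\limsup_{n}\PP(\tau\text{ is bad})\le\delta.\]
\end{lem}

\begin{proof}
Put $\alpha=\omega\delta/8$, and choose $C\ge1$ such that
\[\#\{q'\in Q : |q'|\le m+2\rho\}\le Ce^{(\omega+\alpha)m}\qquad\text{for all }m\ge0.\]
We count the elements $q\in Q_n$ whose geodesic word has at least $\delta n$ bad positions. For such a $q$, select the first bad position $t$ together with a corresponding length $l$, then the first bad position which is at least $t+l$, and so on. This gives at most $n/R$ disjoint subwords $a_{t+1}\cdots a_{t+l}$. The intervals $[t,t+l)$ contain all the bad positions, so the total length $L$ of these subwords is at least $\delta n$.

The locations of the subwords are determined by the set of the numbers $t$ and the set of the numbers $t+l$. There are at most $(eR)^{n/R}$ subsets of $\{1,\dots,n\}$ of size at most $n/R$, so there are at most $(eR)^{2n/R}$ choices of locations.

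Once the locations are fixed, $q$ is determined by the images in $Q$ of the selected subwords and of the remaining subwords. The former can be chosen in at most $e^{\omega L/2}$ ways. There are at most $n/R+1$ of the latter, and by Lemma~\ref{lem:coding}(i) their images can be chosen in at most $C^{n/R+1}e^{(\omega+\alpha)(n-L)}$ ways. The number of elements $q$ under consideration is thus at most
\[C\,(e^2R^2C)^{n/R}\,e^{(\omega+\alpha)n-\omega\delta n/2}.\]
Choose $R_0$ so that $(e^2R^2C)^{1/R}\le e^\alpha$ for all $R\ge R_0$. The bound is then at most $Ce^{(\omega-\omega\delta/4)n}$, which is $o(\#Q_n)$ by~\eqref{eq:Qn}. For every other $q$, the proportion of bad positions is less than~$\delta$.
\end{proof}

\begin{notation}
We fix an integer $K\ge1$ such that $2\,\#S\le e^{\omega K/4}$. For a position $t$ and an integer $j\ge0$, we put
\[t^{(j)}=2^j\bigl(\lfloor t/2^j\rfloor+K+1\bigr),\qquad\text{so that}\qquad K2^j<t^{(j)}-t\le(K+1)2^j .\]
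For an integer $J\ge0$, we define a random element $w_J\in G$ and a random function $f_J$ on $G$ by
\[w_J=x_\tau^{-1}x_{\tau^{(J)}},\qquad f_J(y)=B(x_{\tau^{(J)}},x_n)(x_\tau y).\]
\end{notation}

The element $w_J$ is given by the few letters which follow the position $\tau$, and $f_J$ is the contribution of all the later letters, as seen from $x_\tau$. Indeed, \eqref{eq:B} gives
\begin{equation}\label{eq:split}
\norm{b(x_\tau^{-1}x_n)-b(w_J)-f_J}\le D .
\end{equation}
The norm of $f_J$ may tend to infinity with $n$. We show that its value at any given point is nevertheless small.

\begin{prop}\label{prop:local}
For every $h\in N$ and every $\delta>0$, there is an integer $J$ such that, for all $\eps\in[0,1]$ and all $y\in G$,
\[\limsup_n\PP\bigl(|f_J(y)|>\delta\bigr)\le\delta .\]
\end{prop}

\begin{proof}
We shall impose several lower bounds on $J$, none of which depends on $\eps$, $y$ or $n$.

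Let $t$ be a position. The difference $t^{(j+1)}-t^{(j)}$ is a positive multiple of $2^j$, and it is smaller than $(K+2)2^j$. Thus the interval $[t^{(j)},t^{(j+1)}]$ is divided into at most $K+1$ intervals $[s,s+2^j]$, where $s=t^{(j)}+i2^j$ and $0\le i\le K$. We call them the \emph{blocks of level $j$}. For all $s,j\ge0$, put
\[E_{s,j}=B(x_s,x_n)-B(x_s,x_{s+2^j})-B(x_{s+2^j},x_n).\]
We have $\norm{E_{s,j}}\le D$ by~\eqref{eq:B}, and both $E_{s,j}$ and $B(x_s,x_{s+2^j})$ vanish when $s\ge n$. By telescoping,
\begin{equation}\label{eq:tele}
B(x_{t^{(J)}},x_n)(x_ty)=\sum E_{s,j}(x_ty)+\sum B(x_s,x_{s+2^j})(x_ty),
\end{equation}
where both sums are over the blocks of all levels $j\ge J$.

\medskip\noindent\emph{The first sum.} We fix $q$ and $\eta_1,\dots,\eta_n$, and we average over $t$. Fix also $j$ and $0\le i\le K$. The function $E_{t^{(j)}+i2^j,\,j}$ depends on $t$ only through $m=\lfloor t/2^j\rfloor$. It vanishes unless $2^j(m+1)<n$, which leaves at most $n/2^j$ values of $m$. Each value of $m$ comes from at most $2^j$ positions $t$. By Lemma~\ref{lem:coding}(ii), an element of $G$ is equal to $x_ty$ for at most $M$ positions~$t$. H\"older's inequality, applied for each $m$, now gives
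\[\frac1n\sum_{t=1}^n\bigl|E_{t^{(j)}+i2^j,\,j}(x_ty)\bigr|\le\frac1n\cdot\frac n{2^j}\cdot2^{j(1-1/p)}M^{1/p}D\le MD\,2^{-j/p}.\]
Hence, for $t=\tau$, the absolute value of the first sum in~\eqref{eq:tele} has expectation at most $(K+1)MD\sum_{j\ge J}2^{-j/p}$. We take $J$ so large that this is at most $\delta^2/4$. By Markov's inequality, the absolute value then exceeds $\delta/2$ with probability at most $\delta/2$.

\medskip\noindent\emph{The second sum.} Put $C_h=D+\max\{\norm{b(g)} : g\in S\cup Sh\}$. By~\eqref{eq:qc},
\begin{equation}\label{eq:linear}
\norm{b(w)}\le C_hk\qquad\text{if $w$ is a product of $k$ elements of $S\cup Sh$.}
\end{equation}
Let $W_j$ be the set of products of $2^j$ elements of $S\cup Sh$. As $1\in S$, it contains $x_s^{-1}x_{s+2^j}$ for every $s$. Let
\[Y_j=\{u\in G : |b(w)(u)|>2^{-j}\text{ for some }w\in W_j\}.\]
By~\eqref{eq:linear}, each $w\in W_j$ contributes at most $(C_h4^j)^p$ points to $Y_j$. The choice of $K$ therefore gives
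\[\#Y_j\le(2\,\#S)^{2^j}(C_h4^j)^p\le e^{\omega K2^j/4}(C_h4^j)^p.\]
We define
\[\mathcal B_l=\{\pi(yu^{-1}) : u\in Y_j\text{ for some $j$ with }K2^j\le l\}.\]
Then $\#\mathcal B_l\le l\,e^{\omega l/4}(C_hl^2)^p$. If $J$ is large enough, this is at most $e^{\omega l/2}$ for all $l\ge2^J$, and Lemma~\ref{lem:rare} applies with $R=2^J$ and with $\delta/2$ in place of $\delta$. So $\limsup_n\PP(\tau\text{ is bad})\le\delta/2$.

Suppose that $t$ is not bad, and let $[s,s+2^j]$ be a block of level $j\ge J$ with $s<n$. Put $l=s-t$ and $u=x_s^{-1}x_ty$. We have $l>K2^j\ge R$, so the element $\pi(yu^{-1})=\pi(a_{t+1}\cdots a_s)$ does not belong to $\mathcal B_l$. It follows that $u\notin Y_j$, and therefore
\[\bigl|B(x_s,x_{s+2^j})(x_ty)\bigr|=\bigl|b(x_s^{-1}x_{s+2^j})(u)\bigr|\le2^{-j}.\]
The second sum in~\eqref{eq:tele} thus has absolute value at most $(K+1)2^{1-J}$, which is at most $\delta/2$ if $J$ is large enough. Together with the estimate for the first sum, this proves the proposition.
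\end{proof}

We now consider the word without insertions. For $1\le t\le n$, we put
\[\beta_{n,t}=b(a_{t+1}\cdots a_n).\]
We regard $\beta_{n,\tau}$ as a random element of $\R^G$, with the product topology.

\begin{cor}\label{cor:limit}
Along a subsequence, $\beta_{n,\tau}$ converges in law to a random function $\beta\in\R^G$. Moreover, $\beta(y)$ tends to $0$ in probability as $y$ leaves the finite subsets of $G$.
\end{cor}

\begin{proof}
Let $\delta>0$, and apply Proposition~\ref{prop:local} with $h=1$ and $\eps=0$. By \eqref{eq:split} and~\eqref{eq:linear}, we can write $\beta_{n,\tau}=f_J+r$, where $\norm r$ is bounded by a constant $C_\delta$ that does not depend on $n$. For each $y$ we obtain $\limsup_n\PP(|\beta_{n,\tau}(y)|>C_\delta+\delta)\le\delta$. So the laws of each coordinate are tight. As $G$ is countable, the laws of $\beta_{n,\tau}$ are tight as well, and a subsequence converges.

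Let $Y$ be a finite set of points $y$ such that $\PP(|\beta(y)|>2\delta)>2\delta$. For $y\in Y$, the portmanteau theorem gives $\liminf_n\PP(|\beta_{n,\tau}(y)|>2\delta)>2\delta$ along the subsequence. By Proposition~\ref{prop:local}, we then have $\PP(|r(y)|>\delta)>\delta$ for all $y\in Y$ when $n$ is large. Consequently
\[\delta^{p+1}\,\#Y\le\EE\bigl(\norm r^p\bigr)\le C_\delta^p .\]
Thus, for each $\delta>0$, there are only finitely many such points $y$.
\end{proof}

From now on, $n$ is restricted to this subsequence.

\section{Growth tightness}

\subsection{An insertion which can be detected}

If a word with quasi-cocycle value $\beta$ is multiplied on the left by $h$, this value becomes $b(h)+h\beta$, up to an error of norm at most $D$. The next proposition says that the change can be made as large as we like with $h\in N$.

\begin{prop}\label{prop:detect}
Suppose that $G$ is non-amenable, that $b$ is unbounded, and that $N$ is an infinite normal subgroup. Let $\beta\in\R^G$ be a random function such that $\beta(y)\to0$ in probability as $y$ leaves the finite subsets of $G$. Then, almost surely,
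\[\sup_{h\in N}\norm{b(h)+h\beta-\beta}=\infty .\]
\end{prop}

\begin{proof}
Choose distinct elements $h_1,h_2,\dots$ of $N$. For all $g,y\in G$, the sequence $\beta(g^{-1}h_i^{-1}y)$ tends to $0$ in probability. By a diagonal extraction, we can assume that almost surely
\begin{equation}\label{eq:pointwise}
h_ig\beta\to0\text{ pointwise as $i\to\infty$, for every }g\in G.
\end{equation}
Put $c_\beta(g)=b(g)+g\beta-\beta$. Let $\Omega\subset\R^G$ be the set of the functions $\beta$ which satisfy~\eqref{eq:pointwise} and for which $C_\beta=\sup_{h\in N}\norm{c_\beta(h)}$ is finite. We suppose that $\Omega$ has positive probability, and we shall deduce that $b$ is bounded.

Let $\beta\in\Omega$. Since $g\mapsto g\beta-\beta$ satisfies the cocycle identity, $c_\beta$ satisfies the inequality~\eqref{eq:qc}. For $g\in G$ and $h\in N$, we apply it to the two factorizations $h\cdot g=g\cdot(g^{-1}hg)$. As $g^{-1}hg\in N$, we obtain
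\[\norm{h\,c_\beta(g)-c_\beta(g)}\le2D+2C_\beta .\]
Now $h_i\,c_\beta(g)$ tends to $0$ pointwise, by~\eqref{eq:pointwise} and because $b(g)\in\ell^p(G)$. Fatou's lemma gives
\begin{equation}\label{eq:cbounded}
\norm{c_\beta(g)}\le2D+2C_\beta\qquad\text{for all }g\in G.
\end{equation}

Fix one function $\beta_0\in\Omega$. For $\beta\in\Omega$, the functions
\[h_i(\beta-\beta_0)-(\beta-\beta_0)=c_\beta(h_i)-c_{\beta_0}(h_i)\]
have bounded norms, so \eqref{eq:pointwise} and Fatou's lemma show that $\beta-\beta_0\in\ell^p(G)$. It follows that $\beta_0$ tends to $0$ at infinity. Otherwise there would be $\delta>0$ and distinct points $y_k$ with $|\beta_0(y_k)|\ge\delta$. We would then have $\liminf_k|\beta(y_k)|\ge\delta$ for every $\beta\in\Omega$, although $\beta(y_k)\to0$ in probability and $\Omega$ has positive probability.

For $\delta>0$, let $T_\delta(v)=\operatorname{sign}(v)\max(|v|-\delta,0)$. The map $T_\delta$ is $1$-Lipschitz on $\R$, and $T_\delta\circ\beta_0$ has finite support. So \eqref{eq:reiter} gives
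\[\norm{T_\delta\circ\beta_0}\le C_0\sum_{s\in S}\norm{s\beta_0-\beta_0}=C_0\sum_{s\in S}\norm{c_{\beta_0}(s)-b(s)},\]
and the right-hand side is finite by~\eqref{eq:cbounded}. Letting $\delta$ tend to $0$, we find that $\beta_0\in\ell^p(G)$. But then $\norm{b(g)}\le\norm{c_{\beta_0}(g)}+2\norm{\beta_0}$ is bounded, again by~\eqref{eq:cbounded}. This is a contradiction.
\end{proof}

\subsection{Entropy of the insertions}

\begin{theo}\label{theo:main}
Let $G$ be a non-amenable group with an unbounded quasi-cocycle $b\colon G\to\ell^p(G)$, where $1\le p<\infty$. Then every geometric action of $G$ is growth tight.
\end{theo}

\begin{proof}
Let $N$ be an infinite normal subgroup, and let $Q=G/N$. Since $\omega(G)>0$, we can assume that $\omega(Q)>0$, and use the notation of Section~\ref{sec:words}.

\medskip\noindent\emph{Choice of the parameters.} Let $\beta$ be the random function of Corollary~\ref{cor:limit}. By Proposition~\ref{prop:detect}, and because $G$ is countable, there are $h\in N$, a nonempty finite set $F\subset G$ and $c>0$ such that
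\[\PP\bigl(\norm{b(h)+h\beta-\beta}_F>5D+2\bigr)>2c .\]
This condition defines an open subset of $\R^G$. Hence, for large $n$, the event
\[\mathcal C=\bigl\{\norm{b(h)+h\beta_{n,\tau}-\beta_{n,\tau}}_F>5D+2\bigr\}\]
has probability at least $2c$. Put $\lambda=|h|+2\rho$, and choose $\delta\in(0,c)$ so small that
\begin{equation}\label{eq:delta}
c\log\frac1{2\delta}-\log2\ \ge\ \lambda\,\omega(G)+1 .
\end{equation}
Put $F'=F\cup h^{-1}F$ and $\delta'=\delta/(4\,\#F')$. Let $J$ be given by Proposition~\ref{prop:local} for $h$ and $\delta'$. Finally, let
\[\eps=\frac{\delta}{4(K+1)2^J}.\]
None of these parameters depends on $n$. We consider the random word of Definition~\ref{def:model} for this $h$ and this $\eps$, and we put $\gamma_t=x_t^{-1}x_n$.

\medskip\noindent\emph{The later insertions have little effect.} We claim that, for large $n$, the event
\[\mathcal A=\bigl\{\norm{b(\gamma_\tau)-\beta_{n,\tau}}_{F'}\le2D+1\bigr\}\]
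has probability at least $1-\delta$. Let $w_J^0$ and $f_J^0$ be defined like $w_J$ and $f_J$, with the same $q$ and $\tau$, but with every $\eta_t$ replaced by $0$. The probability that $\eta_t=1$ for some $t\in(\tau,\tau^{(J)}]$ is at most $\eps(K+1)2^J=\delta/4$, and outside this event $w_J=w_J^0$. Next, we apply Proposition~\ref{prop:local} at every point of $F'$, once with the parameter $\eps$ and once with the parameter $0$. It shows that $|f_J|\le\delta'$ and $|f_J^0|\le\delta'$ on $F'$, except with probability at most $\delta/2+o(1)$. When all these conditions hold, two applications of~\eqref{eq:split} give
\[\norm{b(\gamma_\tau)-\beta_{n,\tau}}_{F'}\le2D+\norm{f_J}_{F'}+\norm{f_J^0}_{F'}\le2D+2\delta'\,\#F'\le2D+1 .\]
This proves the claim.

\medskip\noindent\emph{A test for one insertion.} For $1\le t\le n$, let $Z_t=1$ if
\[\norm{b(h^{\eta_t}\gamma_t)-\beta_{n,t}}_F>2D+1,\]
and let $Z_t=0$ otherwise. Since $h^{\eta_t}\gamma_t=(x_{t-1}a_t)^{-1}x_n$, the variable $Z_t$ is a function of $x_n$, $q$ and $\eta_1,\dots,\eta_{t-1}$.

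If $\mathcal A$ holds and $\eta_\tau=0$, then $Z_\tau=0$. If $\mathcal A$ and $\mathcal C$ hold and $\eta_\tau=1$, then $Z_\tau=1$, because \eqref{eq:qc} gives
\begin{align*}
\norm{b(h\gamma_\tau)-\beta_{n,\tau}}_F
&\ge\norm{b(h)+h\beta_{n,\tau}-\beta_{n,\tau}}_F-\norm{b(\gamma_\tau)-\beta_{n,\tau}}_{h^{-1}F}-D\\
&>(5D+2)-(2D+1)-D=2D+1 .
\end{align*}
The events $\mathcal A$ and $\mathcal C$ are determined by $q$, $\tau$ and the $\eta_t$ with $t>\tau$, and $\eta_\tau$ is independent of these data. For large $n$ we therefore have
\[\PP(Z_\tau=1\mid\eta_\tau=1)\ge2c-\delta\ge c\qquad\text{and}\qquad\PP(Z_\tau=1)\le\eps+\delta\le2\delta<1 .\]
By Lemma~\ref{lem:test} and~\eqref{eq:delta}, it follows that $I(\eta_\tau;Z_\tau)\ge\eps(\lambda\,\omega(G)+1)$. As $\eta_\tau$ is independent of~$\tau$, we obtain
\begin{equation}\label{eq:info}
\frac1n\sum_{t=1}^nI(\eta_t;Z_t)=I(\eta_\tau;Z_\tau\mid\tau)=I(\eta_\tau;Z_\tau,\tau)\ge\eps\bigl(\lambda\,\omega(G)+1\bigr).
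\end{equation}

\medskip\noindent\emph{The entropy of $x_n$.} The element $x_n$ determines $q=\pi(x_n)$, and it is determined by $q$ and $\eta_1,\dots,\eta_n$. By the chain rule,
\[H(x_n)=H(q)+I(\eta_1,\dots,\eta_n;x_n\mid q)=\log\#Q_n+\sum_{t=1}^nI(\eta_t;x_n\mid q,\eta_1,\dots,\eta_{t-1}).\]
Since $\eta_t$ is independent of $(q,\eta_1,\dots,\eta_{t-1})$, the term of index $t$ is equal to $I(\eta_t;x_n,q,\eta_1,\dots,\eta_{t-1})$, which is at least $I(\eta_t;Z_t)$. Thus \eqref{eq:Qn} and~\eqref{eq:info} give
\begin{equation}\label{eq:lower}
H(x_n)\ge n\,\omega(Q)+n\eps\bigl(\lambda\,\omega(G)+1\bigr)+o(n).
\end{equation}

On the other hand, let $k=\eta_1+\dots+\eta_n$. The insertions cut the geodesic word into at most $k+1$ subwords, so Lemma~\ref{lem:coding}(i) gives $|x_n|\le n+2\rho+\lambda k$. Given $k$, the element $x_n$ therefore takes at most $\exp\bigl((\omega(G)+o(1))(n+2\rho+\lambda k)\bigr)$ values, where the term $o(1)$ is uniform in $k$. As $H(k)\le\log(n+1)$ and $\EE(k)=\eps n$, we have
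\begin{equation}\label{eq:upper}
H(x_n)\le H(k)+H(x_n\mid k)\le n\,\omega(G)(1+\lambda\eps)+o(n).
\end{equation}
Comparing \eqref{eq:lower} with~\eqref{eq:upper} and letting $n$ tend to infinity, we conclude that $\omega(G)\ge\omega(Q)+\eps$.
\end{proof}

\begin{rem}
Non-amenability cannot be omitted. The group $\Z$ is not growth tight, and yet it has an unbounded cocycle $g\mapsto gf-f$ with values in $\ell^p(\Z)$, where $f$ is the indicator function of the positive integers.
\end{rem}

\subsection{Cayley graphs and Riemannian covers}

\begin{cor}\label{cor:groups}
Let $G$ be a finitely generated group which satisfies one of the following conditions:
\begin{enumerate}[\rm (i)]
\item the first $\ell^2$-Betti number of $G$ is positive;
\item $G$ is non-amenable, and $H^1(G,\ell^p(G))\ne0$ for some $1<p<\infty$;
\item $G$ is acylindrically hyperbolic.
\end{enumerate}
Then every geometric action of $G$ is growth tight. In particular, $G$ is growth tight for every finite generating set.
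\end{cor}

For word metrics, case (iii) is the theorem of Ding and Yang~\cite{DY} mentioned in the introduction.

\begin{proof}
We check the hypotheses of Theorem~\ref{theo:main}. For $1<p<\infty$, the space $\ell^p(G)$ is uniformly convex, so an affine isometric action with a bounded orbit fixes the circumcentre of this orbit. A bounded cocycle is therefore a coboundary, and in case (ii) there is an unbounded cocycle.

Amenable groups have vanishing first $\ell^2$-Betti number~\cite{CG}. For a finitely generated non-amenable group, this number vanishes if and only if $H^1(G,\ell^2(G))=0$, see~\cite{BV}. Hence (i) implies (ii).

Finally, an acylindrically hyperbolic group contains a non-abelian free group, and the space of its quasi-cocycles with values in $\ell^2(G)$, modulo cocycles and bounded maps, is infinite-dimensional~\cite{HO,Osin2}. In particular, it is non-amenable and has an unbounded quasi-cocycle.
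\end{proof}

Recall that the \emph{volume entropy} of a Riemannian cover of a closed manifold is the exponential growth rate of the volume of its balls around a fixed point.

\begin{cor}\label{cor:riem}
Let $V$ be a closed connected Riemannian manifold whose fundamental group satisfies one of the conditions of Corollary~\ref{cor:groups}. Then every connected normal cover of $V$ with infinite fundamental group has strictly smaller volume entropy than the universal cover.
\end{cor}

\begin{proof}
The group $G=\pi_1(V)$ acts geometrically on the universal cover $X$. The given cover is $X/N$ for an infinite normal subgroup $N$. The group $G/N$ acts freely and cocompactly on $X/N$, and an element $q\in G/N$ moves the image of $o$ by the distance $|q|$. Thus the volume of the ball of radius $r$ about this point lies between $\operatorname{vol}(V)\,\#\{q : |q|\le r-\rho\}$ and $\operatorname{vol}(V)\,\#\{q : |q|\le r+\rho\}$. The volume entropy of $X/N$ is therefore $\omega(G/N)$, that of $X$ is $\omega(G)$, and Corollary~\ref{cor:groups} applies.
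\end{proof}

\end{document}
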